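\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\frakB}{{\mathfrak B}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\hh}{{\mathbf h}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ini}{in}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Dimension of the moduli space of algebras]{The dimension of the moduli space of commutative algebras in every rank}
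\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14D20; Secondary 13E10, 13P10, 14C05}

\begin{abstract}
Poonen showed that the moduli space $\frakB_n$ of based commutative algebras
of rank $n$ has dimension $\frac{2}{27}n^3+O(n^{8/3})$,
and guessed an exact formula.
We prove his formula for every $n$ and over every field:
the dimension is $n^2$ if $n\le 10$, and is
$n^2+r\bigl(\binom d2-r\bigr)-d^2$ if $n \ge 11$,
where $d=\lfloor (2n-2)/3\rfloor$ and $r=n-1-d$.
For $n\ge 11$, exactly one component has this dimension.
We also find the exact dimension of what remains when the local algebras with
$\mm^3=0$ are removed, and we list all components of dimension larger than that.
The same results hold for algebras with $m$ generators whenever $m\ge n/2$.
This determines the dimension of the Hilbert scheme of $n$ points in $\Aff^m$
for all $n$ and all $m\ge n/2$.
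\end{abstract}

\maketitle

\section{The moduli space and the formula}
\label{S:formula}

In this paper an algebra is commutative, associative and unital,
of finite rank $n\ge 1$ over a field $k$.
Extending $k$ does not change dimensions,
so we take $k$ to be algebraically closed unless we say otherwise.
Its characteristic is arbitrary.

The multiplication table and the identity element of an algebra with an ordered basis
are given by $n^3+n$ constants.
The algebra axioms cut out a closed subscheme $\frakB_n$ of $\Aff^{n^3+n}_\Z$,
the \defi{moduli space of based rank-$n$ algebras} of \cite{Poonen}.
The group $\GL_n$ acts on the fiber $\frakB_{n,k}$ by change of basis,
and its orbits are the isomorphism classes.
If $A$ is local with maximal ideal $\mm$,
its \defi{Hilbert function} is the sequence of numbers $h_i=\dim \mm^i/\mm^{i+1}$,
and its \defi{embedding dimension} is $h_1$.

\begin{definition}
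For integers $d,r\ge 0$ and $n,m\ge 1$, put
\begin{align*}
  f(d,r)&:=r\left(\binom d2-r\right)-d^2,\\
  \delta(n,m)&:=\max\bigl(\{0\}\cup\{f(d,n-1-d): 0\le d\le \min(m,n-1)\}\bigr),
\end{align*}
and $\delta(n):=\delta(n,n)$.
\end{definition}

The local algebras with Hilbert function $(1,d,r)$
form a family of dimension $n^2+f(d,r)$ in $\frakB_{n,k}$,
and the \'etale algebras form one of dimension $n^2$.
Thus $n^2+\delta(n)$ is a lower bound for $\dim\frakB_{n,k}$.
Poonen \cite[Remark~9.5]{Poonen} guessed that
\begin{equation}
\label{E:guess}
  \dim \frakB_{n,k}=n^2+\delta(n)\qquad\text{for all $n \ge 1$.}
\end{equation}
We prove \eqref{E:guess} in Theorem~\ref{T:main}.
The proof gives more: the algebras that are not local with $\mm^3=0$
form a family of dimension exactly $n^2+\delta(n-1)$.
This identifies roughly the $\frac43\sqrt n$ largest components of $\frakB_{n,k}$.
Theorem~\ref{T:Hilbert} is the corresponding result for Hilbert schemes.
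No step uses a computer.

\begin{remark}
The estimate $\dim\frakB_{n,k}=\frac2{27}n^3+O(n^{8/3})$ was announced by
Neretin \cite{Neretin} and proved in \cite[Theorem~10.10]{Poonen},
by adapting the enumeration of $p$-groups in \cite{Higman,Sims}.
For the related problem of counting commutative rings of order $p^n$,
Blackburn and McLean \cite{BM} obtained the error term $O(n^{5/2})$ in the exponent.
(They also repaired the reduction in \cite[Lemma~11.1]{Poonen}, which we do not use.)
Recently Li and Qiao \cite[\S1.3]{LQ} announced an asymptotic formula
for the number of these rings as $n\to\infty$ with $p$ fixed,
and that almost all of them are local with $\mm^3=0$.
The dimension of $\frakB_{n,k}$ corresponds instead to fixing $n$
and letting the field grow.
At the other end of the range, the irreducible components are classified
for $n\le 8$ in \cite{CEVV} (in characteristic not $2$ or $3$)
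and for $n=9,10$ in \cite{GKS}; we do not use these classifications.
The components formed by algebras with Hilbert function $(1,d,r)$
go back to Iarrobino and Emsalem \cite{IE} and Shafarevich \cite{Shafarevich}.
\end{remark}

\begin{remark}
We bound each family of local algebras by a tangent space at a Borel-fixed monomial ideal.
Jelisiejew and Keneshlou \cite{JK} used such tangent spaces
to bound punctual Hilbert schemes of small length,
and the stratification by initial ideals is standard; see \cite{NS}, for instance.
The integer $s$ of Section~\ref{S:gin} is a variant of an invariant of Sims \cite{Sims}.
The use of associativity to constrain the products of the generators after the first $s$
also comes from his method.
What is new here is an estimate for the tangent space that is uniform in $n$
and yet accurate enough for small $n$.
\end{remark}

\section{Comparison with Hilbert schemes}
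\label{S:comparison}

\begin{definition}
A \defi{locus} is a $\GL_n$-stable constructible subset $X$ of $\frakB_{n,k}$.
Its \defi{excess} is $\ex X:=\dim X-n^2$.
For $m\ge1$, let $\frakB_{n,k}^{(m)}$ be the locus of algebras
that can be generated by $m$ elements.
\end{definition}

An algebra lies in $\frakB_{n,k}^{(m)}$ if and only if
each of its local factors has embedding dimension at most $m$.
In particular $\frakB_{n,k}^{(n)}=\frakB_{n,k}$.

\begin{lemma}
\label{L:Hilbert}
The locus $\frakB_{n,k}^{(m)}$ is open.
Its irreducible components correspond bijectively to those of $\Hilb_n(\Aff^m)_k$,
and a component of excess $\epsilon$ corresponds to one of dimension $nm+\epsilon$.
\end{lemma}

\begin{proof}
The based algebras equipped with $m$ generators form a $\GL_n$-torsor
over $\Hilb_n(\Aff^m)_k$.
They also form an open subscheme of $\frakB_{n,k}\times\Aff^{nm}$
\cite[Proposition~4.1]{Poonen}, whose projection is $\frakB_{n,k}^{(m)}$.
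Both maps are smooth with irreducible fibers, of dimensions $n^2$ and $nm$ respectively.
\end{proof}

\begin{lemma}
\label{L:product}
Let $X_i\subseteq\frakB_{n_i,k}$ be nonempty loci for $i=1,2$, and let $n=n_1+n_2$.
The locus $X \subseteq \frakB_{n,k}$ of algebras isomorphic to $A_1\times A_2$
with $A_i\in X_i$ satisfies $\ex X=\ex X_1+\ex X_2$.
\end{lemma}

\begin{proof}
Forming the product and changing the basis gives a surjection
$\GL_n\times X_1\times X_2\to X$.
A point of the fiber above $A$ is a decomposition of $A$ of the required kind,
together with a basis of each factor.
Since $A$ has finitely many idempotents, the fiber has dimension $n_1^2+n_2^2$.
\end{proof}

Let $\hh=(1,d,h_2,h_3,\ldots)$ be the Hilbert function of a local algebra of rank $n$.
Write $S=k[x_1,\ldots,x_d]$, and write $\mm$ also for the ideal $(x_1,\ldots,x_d)$.
Let $L_\hh\subseteq\frakB_{n,k}$ be the locus of local algebras with Hilbert function $\hh$.
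Let $P_\hh$ be the variety of $\mm$-primary ideals $I\subseteq S$
such that $S/I$ has Hilbert function $\hh$;
it is locally closed in a Grassmannian of subspaces of $S/\mm^{n+1}$.

\begin{lemma}
\label{L:stratum}
We have $\ex L_\hh=\dim P_\hh-d(n-1)$.
If $P_\hh$ is irreducible, then so is $L_\hh$.
\end{lemma}

\begin{proof}
The pairs consisting of $I\in P_\hh$ and a basis of $S/I$
form a $\GL_n$-torsor over $P_\hh$, which maps onto $L_\hh$.
The fiber above $A$ is the set of $d$-tuples generating the maximal ideal of $A$.
This is a nonempty open subset of an affine space of dimension $d(n-1)$.
\end{proof}

\section{Dimension: lower bound}
\label{S:lower}

Lemma~\ref{L:Z} and the maximization in Lemma~\ref{L:maximum}
are essentially \cite[Lemma~9.1 and Theorem~9.2]{Poonen}.

\begin{lemma}
\label{L:Z}
For $0\le r\le\binom{d+1}2$, the locus $Z_{d,r}:=L_{(1,d,r)}$
is irreducible of excess $f(d,r)$.
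\end{lemma}

\begin{proof}
Here $P_\hh$ is the Grassmannian of codimension-$r$ subspaces of $\mm^2/\mm^3$,
of dimension $r\bigl(\binom{d+1}2-r\bigr)$.
Subtract $d(n-1)=d(d+r)$.
\end{proof}

Put $d_n:=\lfloor(2n-2)/3\rfloor$.

\begin{lemma}
\label{L:maximum}
If $n\le10$, then $\delta(n,m)=0$.
Suppose that $11\le n\le 2m$, and let $d=\min(m,d_n)$ and $r=n-1-d$.
Then $d\ge6$ and $4\le r<d$.
Moreover $\delta(n,m)=f(d,r)>0$, and no other pair attains the maximum defining $\delta(n,m)$.
\end{lemma}

\begin{proof}
For all $d$ and $r$ we have
\[
  f(d,r)-f(d+1,r-1)=\tfrac12(d+2)(d+3-2r)-1 .
\]
So for $n\ge3$, the function $d\mapsto f(d,n-1-d)$
increases strictly up to $d_n$ and decreases strictly afterwards.
Its maximum values for $n=1,\ldots,10$ are $0,-1,-2,-4,-6,-7,-8,-7,-4,0$.

If $11\le n\le 2m$, then $n/2\le \min(m,d_n)\le(2n-2)/3$,
which gives the bounds on $d$ and $r$.
For $d\ge 6$ and $j<d$ we have
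\begin{equation}
\label{E:step}
  f(d,j+1)-f(d,j)=\binom d2-2j-1\ge\binom d2-2d+1>0.
\end{equation}
Hence $f(d,r)\ge f(d,4)=d^2-2d-16>0$.
\end{proof}

\begin{lemma}
\label{L:superadditive}
Let $2\le n\le 2m$.
Then $\delta(n-1,m)\le\delta(n,m)$, strictly if $n\ge11$.
If $n=n_1+n_2$ with $n_1,n_2\ge1$, then
$\delta(n_1,m)+\delta(n_2,m)\le\delta(n-1,m)$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{L:maximum} and \eqref{E:step}.
For the second, assume $n_1\ge n_2$.
If $n_2\le10$, use the first assertion.
Otherwise write $\delta(n_2,m)=f(d,r)$ as in Lemma~\ref{L:maximum}.
Since $\min(m,d_\nu)\ge d$ for $\nu\ge n_2$, \eqref{E:step} shows that
each of the $d+r$ steps from $\delta(n_1,m)$ to $\delta(n-1,m)$
is at least $\binom d2-2d+1$.
Finally,
\[
  (d+r)\left(\binom d2-2d+1\right)-f(d,r)
  =d\left(\binom d2-2d\right)+(d-r)^2+d+r>0 . \qedhere
\]
\end{proof}

\section{Dimension: upper bound}
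\label{S:upper}

The goal of this section is Proposition~\ref{P:local},
which bounds $\ex L_\hh$ when $h_3\ne0$.

\subsection{Sets of monomials}

Order the monomials of each degree lexicographically with $x_1<x_2<\cdots$.
That is, $v'<v$ if $v'$ has the smaller exponent
at the last variable where the exponents differ.
The quadratic monomials thus begin $x_1^2<x_1x_2<x_2^2<x_1x_3$.
The \defi{initial segment} of degree $i$ and size $N$
consists of the $N$ smallest monomials of degree $i$.
If $T$ is a finite set of monomials of degree $i$,
let $T^+$ be the set of monomials of degree $i+1$
all of whose divisors of degree $i$ lie in $T$.
We use two classical theorems, both valid in every characteristic.
\begin{enumerate}
\item[(M)] (Macaulay; see \cite[Theorem~4.2.10]{BH}.)
Among the sets $T$ of given degree and size, the initial segment maximizes $\#T^+$.
\item[(G)] (Green \cite{Green}; see \cite[Theorem~4.2.12]{BH}.)
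Let $R$ be the quotient of $S$ by a homogeneous ideal,
and let $\ell$ be a general linear form.
Then $\dim(R/\ell R)_i$ is at most the number of monomials not divisible by $x_1$
in the initial segment of degree $i$ and size $\dim R_i$.
\end{enumerate}

For real $N\ge0$, define
\[
  \psi(N):=\tfrac12 N\bigl(1+\sqrt N\bigr).
\]
This function is increasing and superadditive, and $\psi(N)\le N(N+3)/4$.

\begin{lemma}
\label{L:psi}
If $T$ is a set of $N$ monomials of degree $i\ge2$, then $\#T^+\le\psi(N)$.
\end{lemma}

\begin{proof}
By (M), we may assume that $T$ is a nonempty initial segment.
Let $x_a$ be the last variable that occurs in it.
Then $T$ contains all monomials of degree $i$ in $x_1,\ldots,x_{a-1}$.
If $a=1$, then $\#T^+=1=\psi(1)$, so assume $a\ge2$.

Suppose that $i=2$.
Then $N=\binom a2+c$ with $1\le c\le a$, and $\#T^+=\binom{a+1}3+\binom{c+1}2$.
The difference between this expression and $\psi(N)$
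is a convex function of the real variable $c\in[0,a]$,
because $\psi''\le3/8$ on $[1,\infty)$.
At the two endpoints, $N=\binom{y+1}2$ for some $y \ge 1$,
and the expression equals $N(y+2)/3$.
This is at most $\psi(N)$, because $2(2y+1)^2\le9y(y+1)$.

Suppose that $i\ge3$.
Give each pair $(v,l)\in T\times\{1,\ldots,a\}$
a weight equal to the exponent of $x_l$ in $x_lv$.
The total weight is $N(a+i)$,
and the pairs whose product $x_lv$ is a given element of $T^+$ have total weight $i+1$.
Hence $\#T^+\le N(a+i)/(i+1)\le N(a+3)/4$.
This is at most $\psi(N)$ if $N\ge(a+1)^2/4$.
The last inequality holds for $a\ge3$, since $N>\binom{a+1}3$.
For $a=2$ it holds unless $N=2$, and then $\#T^+\le2\le\psi(2)$.
\end{proof}

\subsection{Generic initial ideals}
\label{S:gin}

For the rest of Section~\ref{S:upper},
fix a Hilbert function $\hh=(1,d,h_2,h_3,\ldots)$ of rank $n$ with $h_3\ge1$.
Put
\[
  r_i:=h_i+h_{i+1}+\cdots,\qquad r:=r_2,\qquad e:=r_3,\qquad C:=\binom d2 .
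\]
Thus $n=1+d+r$, and $r=\dim\mm^2$ and $e=\dim\mm^3$ for each algebra in $L_\hh$.

The \defi{initial monomial} of a nonzero polynomial
is the largest monomial in its homogeneous part of lowest degree.
For $I\in P_\hh$, the initial monomials of the elements of $I$
span a monomial ideal $\ini(I)\in P_\hh$.
For a monomial ideal $J \in P_\hh$, let $U_J$ be the set of $I \in P_\hh$ with $\ini(I)=J$.

\begin{lemma}
\label{L:gin}
There is a monomial ideal $J\in P_\hh$ with $\dim U_J=\dim P_\hh$
that is preserved by every substitution $x_i\mapsto x_i+cx_j$ with $i<j$ and $c\in k$.
\end{lemma}

\begin{proof}
Let $Y$ be a component of $P_\hh$ of maximal dimension; it is stable under $\GL_d$.
The sets $U_J$ are constructible and finite in number,
so one of them contains a dense open subset $V$ of $Y$.
Choose $I\in V$.
Then $\ini(gI)=J$ for general $g\in\GL_d$.
So $J$ is the generic initial ideal of the homogeneous ideal
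generated by the lowest-degree forms of the elements of $I$.
By the theorem of Galligo, Bayer and Stillman \cite[Theorem~15.20]{Eisenbud},
a generic initial ideal over an infinite field is preserved by these substitutions.
\end{proof}

Fix such a $J$.
In any characteristic, it has the following property.
\begin{equation}
\label{E:Borel}
\text{If $i<j$, replacing every $x_i$ by $x_j$ in a monomial of $J$
gives a monomial of $J$.}
\end{equation}
Call the monomials outside $J$ \defi{standard},
and let $T_i$ be the set of the $h_i$ standard monomials of degree $i$.
Define
\begin{itemize}
\item $s$ to be the largest index such that $x_s$ divides an element of $T_2$;
\item $\rho$ to be the number of standard monomials of degree at least $3$
that are divisible by $x_1$;
\item $\kappa$ to be the number of quadratic monomials of $J$
in the variables $x_1,\ldots,x_{s-1}$;
\item $\phi_i:=\max(\#T_i^+-h_i,\,0)$ for $i\ge2$.
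\end{itemize}
Finally, put
\[
  b:=h_2-s,\qquad t:=d-s,\qquad u:=r-s=b+e,\qquad w:=C-\binom s2=st+\binom t2 .
\]

\begin{lemma}
\label{L:invariants}
These numbers have the following properties.
\begin{enumerate}
\item[(a)] The monomial $x_1x_s$ is standard, and $\kappa\ge\binom s2-h_2+1$.
If $s=1$, then $b=0$ and all $\phi_i$ vanish.
\item[(b)] We have $b\ge0$ and $\phi_2\le\psi(b) \le b(b+3)/4$.
For $i\ge3$, we have $\phi_i\le h_i(h_i-1)/4$.
\item[(c)] We have $\sum_{i\ge2}\phi_i\le\psi(u-\rho)$.
\item[(d)] We have $\rho\le e\le\psi(\rho)$.
In particular, $\rho=e$ if $e\le2$; $\rho\ge3$ if $e\ge3$; and $\rho\ge4$ if $e\ge5$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $s=1$, the standard monomials of degree at least $2$ are powers of $x_1$,
and the assertions are clear.
Suppose $s \ge 2$.
If $x_1x_j\in J$ with $2\le j\le s$, then \eqref{E:Borel} gives $x_1x_s\in J$,
and then $x_ix_s\in J$ for all $i$.
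This contradicts the definition of $s$.
So $x_1x_2,\ldots,x_1x_s$ are standard.
In particular, at most $h_2-1$ of the $\binom s2$ quadratic monomials
in $x_1,\ldots,x_{s-1}$ are standard.

(b) Let $b_i$ be the number of elements of $T_i$ not divisible by $x_1$.
At most $h_i$ elements of $T_i^+$ are divisible by $x_1$,
and by Lemma~\ref{L:psi} at most $\psi(b_i)$ are not.
Thus $\phi_i\le\psi(b_i)$.
Lemma~\ref{L:psi} also gives $\phi_i\le\psi(h_i)-h_i\le h_i(h_i-1)/4$.
If $x_1^2$ is standard, then $b_2=b$, and (b) follows.

Suppose instead that $x_1^2\in J$ (this happens only in characteristic $2$).
By \eqref{E:Borel}, all squares lie in $J$.
So $T_2$ is the edge set of a graph on $\{1,\ldots,s\}$,
and $T_2^+$ is its set of triangles.
Vertex $1$ is joined to every other vertex, and there are $b+1$ further edges.
Since $h_3\ge1$, there is a triangle, so $b\ge0$.
Choose one of the further edges.
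There are $b+1$ triangles through vertex $1$,
at most $s-3$ others through the chosen edge,
and at most $\psi(b)$ remaining ones.
So again $\#T_2^+\le h_2+\psi(b)$.

(c) We have $b+\sum_{i\ge3}b_i=b+e-\rho=u-\rho$, and $\psi$ is superadditive.

(d) The substitutions in Lemma~\ref{L:gin} and the diagonal matrices preserve $J$,
and they move $x_1$ through a dense set of linear forms.
So (G) applies to $R=S/J$ and $\ell=x_1$.
Let $i\ge3$, let $T$ be the initial segment of degree $i$ and size $h_i$,
and let $T'=\{v:x_1v\in T\}$.
By (G), $\#T'\le h_i-b_i$.
Replacing one factor of an element of $T$ by $x_1$ gives an element of $T$,
so $T\subseteq(T')^+$.
By Lemma~\ref{L:psi}, $h_i\le\psi(h_i-b_i)$.
Summing over $i\ge3$ gives $e\le\psi(\rho)$.
The inequality $\rho \le e$ is trivial.
For the last sentence, note that $\psi(0)=0$, $\psi(1)=1$, $\psi(2)<3$ and $\psi(3)<5$.
\end{proof}

\subsection{The tangent space}

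Define the integer $Q$ by
\[
  \ex L_\hh=rC-d^2-Q .
\]
We want lower bounds for $Q$.

\begin{proposition}
\label{P:tangent}
We have
\[
  Q\ge\sum_{i\ge2}h_i^2-\sum_{i\ge2}\phi_ir_{i+1}+\rho w+\kappa .
\]
\end{proposition}

\begin{proof}
Say that a standard monomial $v'$ is \defi{allowed} for a monomial $v\in J$
if $\deg v'>\deg v$, or if the degrees are equal and $v'<v$.
The subspaces of $S/\mm^{n+1}$ whose initial monomials are those of $J$ form a Schubert cell.
Each of them has a unique basis of the form $v-\sum c_{v,v'}v'$,
where $v$ runs through the monomials of $J$ of degree at most $n$
and the sum is over the $v'$ allowed for $v$.
The condition of being an ideal makes $U_J$ a closed subscheme of this cell.
Let the multiplicative group act on $x_i$ with weight $M^{d+1}-M^i$, for a large integer $M$.
Then $v'$ has larger weight than $v$ whenever it is allowed for $v$.
So the action contracts the cell to the point $J$, and it preserves $U_J$.
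Hence every component of $U_J$ contains $J$,
and $\dim U_J$ is at most the dimension of the tangent space at $J$.

A tangent vector is an $S$-linear map $\theta\colon J\to S/J$
that sends each monomial $v$ to a combination of monomials allowed for $v$.
It is determined by its values on the minimal monomial generators of $J$.
There are $C+d-h_2$ generators of degree $2$.
For $i\ge2$, there are $\#T_i^+-h_{i+1}\le h_i+\phi_i-h_{i+1}$ of degree $i+1$.
At most $r_i$ monomials are allowed for a generator of degree $i$.
A first bound for the dimension is therefore
\[
  (C+d-h_2)r+\sum_{i\ge2}(h_i+\phi_i-h_{i+1})r_{i+1}
  =(C+d)r-\sum_{i\ge2}h_i^2+\sum_{i\ge2}\phi_ir_{i+1}.
\]

We improve this on two disjoint sets of quadratic generators.
First, the standard monomial $x_1x_s$ is not allowed
for any of the $\kappa$ quadratic generators in $x_1,\ldots,x_{s-1}$.
This lowers the bound by $\kappa$.
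Second, consider the $w$ generators $x_ix_j$ with $2\le i\le j$ and $j>s$.
For these, $x_1x_j\in J$, so
\[
  x_1\,\theta(x_ix_j)=x_i\,\theta(x_1x_j).
\]
Multiplication by $x_1$ on $\mm^2/J$ has rank $\rho$.
Once $\theta(x_1x_j)$ is known, the value $\theta(x_ix_j)$ is thus confined to
a translate of a subspace of dimension $r-\rho$.
This lowers the bound by $\rho w$.
Now apply Lemmas \ref{L:stratum} and~\ref{L:gin}, using $d(n-1)=d^2+dr$.
\end{proof}

Most of the negative term in Proposition~\ref{P:tangent} is absorbed by $\sum h_i^2$.
What is left is
\[
  E:=\sum_{i\ge2}\phi_i\max(r_{i+1}-4,\,0).
\]

\begin{corollary}
\label{C:Q}
We have
\begin{equation}
\label{E:Q}
  Q\ge 2C+r+(\rho-2)w+\kappa-E .
\end{equation}
If $e=2$, then
\begin{equation}
\label{E:Q2}
  Q\ge 2C+r+\binom{r-3}2 .
\end{equation}
\end{corollary}

\begin{proof}
Put $\beta:=b(b+2s-1)$, so that $h_2^2=s^2+b+\beta$.
By Lemma~\ref{L:invariants}(a,b), we have $4\phi_2\le \beta$,
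and $4\phi_i\le h_i^2-h_i$ for $i\ge3$.
Since $\sum\phi_ir_{i+1}\le4\sum\phi_i+E$, Proposition~\ref{P:tangent} gives
\[
  Q\ge s^2+b+e+\rho w+\kappa-E .
\]
This is \eqref{E:Q}, because $s^2+b+e+2w=2C+r$.

If $e=2$, then $\rho=2$ and $E=0$.
Also $\phi_2r_3\le\beta/2$, so we gain $\beta/2$ in the estimate above.
Finally,
\[
  \frac\beta2+\kappa\ge\frac\beta2+\binom s2-h_2+1=\binom{h_2}2-h_2+1=\binom{r-3}2 . \qedhere
\]
\end{proof}

\begin{lemma}
\label{L:E}
Suppose that $E>0$.
\begin{enumerate}
\item[(a)] We have $\rho\ge4$, $s\ge2$ and $u\ge6$.
\item[(b)] If $t\ge u-4$ or $t\ge\frac34(u-1)$, then $E\le(\rho-3)w$.
\item[(c)] In all cases, $E\le(u-5/2)^3/24$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Clearly $e\ge5$, so Lemma~\ref{L:invariants} gives $\rho\ge4$ and $s\ge2$.
If $u=5$, then $b=0$, so $\phi_2=0$;
also $r_{i+1}\le4$ for $i\ge3$, so $E=0$, a contradiction.

(b) With $y=\sqrt\rho\ge2$, we have
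\[
  (\rho-3)\sqrt\rho-\bigl(\psi(\rho)-4\bigr)=\tfrac12(y-2)(y^2+y-4)\ge0 .
\]
So Lemma~\ref{L:invariants}(c,d) gives
$E\le(e-4)\psi(u-\rho)\le(\rho-3)\sqrt\rho\,\psi(u-\rho)$.
Since $\sqrt\rho\le\rho/2$ and $\sqrt{\rho(u-\rho)}\le u/2$,
\[
  \sqrt\rho\,\psi(u-\rho)\le\frac{u-\rho}2\cdot\frac{\rho+u}2\le\frac{u^2-16}4 .
\]
On the other hand, $w\ge t(t+3)/2$ because $s\ge2$.
It therefore suffices to have $2t(t+3)\ge u^2-16$.
The left side is at least $2(u-4)(u-1)$ under the first hypothesis,
and at least $\frac98(u-1)(u+3)$ under the second.
Both are at least $u^2-16$, as $u\ge6$.

(c) Put $y_i=\max(r_i-4,0)$ for $i\ge3$, and $y_2=y_3+b+3/2=u-5/2$.
Whenever $y_{i+1}>0$, Lemma~\ref{L:invariants}(b) gives $\phi_i\le(y_i-y_{i+1})^2/4$.
For $x,y\ge0$ we have $(x+y)^3-y^3-6x^2y=x(x^2-3xy+3y^2)\ge0$.
Hence $\phi_iy_{i+1}\le(y_i^3-y_{i+1}^3)/24$ for all $i\ge2$.
Sum over $i$.
\end{proof}

\subsection{Local algebras with $\mm^3\ne0$}

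The case $e=1$ needs a direct parameter count.

\begin{lemma}
\label{L:cubic}
Suppose that $e=1$. For $1\le a\le\min(d,h_2)$, put
\begin{align*}
  D_a&:=(h_2-a+1)(C-h_2)+\binom a3-d^2-1\\
     &\phantom{:}=f(d,h_2)-1-(a-1)(C-h_2)+\binom a3 .
\end{align*}
Then $D_1\le\ex L_\hh\le\max_a D_a$.
\end{lemma}

\begin{proof}
Let $S_i^*$ be the dual of the degree-$i$ part of $S$.
The ideals in $P_\hh$ correspond to their annihilators in $\bigoplus S_i^*$.
These are the subspaces
\[
  S_0^*\oplus S_1^*\oplus W\oplus k(F_3+F_2),
\]
where $0\ne F_3\in S_3^*$, $F_2\in S_2^*$,
and $W\subseteq S_2^*$ is a subspace of dimension $h_2$
containing the image of the contraction map $S_1\to S_2^*$ defined by $F_3$.
Let $K$ be the kernel of this map and let $a$ be its rank.
Then $F_3$ is a linear functional on $\Sym^3(S_1/K)$.
So, for given $a$, the line $kF_3$ depends on at most $a(d-a)+\binom{a+2}3-1$ parameters,
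with equality if $a=1$.
Then $W$ depends on $(h_2-a)(C+d-h_2)$ parameters,
and $F_2$ modulo $W$ on $C+d-h_2$.
Add these, subtract $d(d+h_2+1)$ as in Lemma~\ref{L:stratum},
and use $\binom{a+2}3-a^2=\binom a3$.
\end{proof}

\begin{proposition}
\label{P:local}
If $h_3\ge1$ and $m\ge\max(d,n/2)$, then $\ex L_\hh<\delta(n-1,m)$.
\end{proposition}

\begin{proof}
By Fogarty's theorem \cite{Fogarty}, $\Hilb_n(\Aff^2)_k$ is irreducible of dimension $2n$.
So by Lemma~\ref{L:Hilbert}, $\frakB_{n,k}^{(2)}$ is irreducible of excess $0$.
The \'etale algebras form a nonempty open subset of it, disjoint from $L_\hh$.
Thus $\ex L_\hh<0$ if $d\le2$.

From now on assume $d\ge3$.
Put $Q_0:=rC-d^2-\delta(n-1,m)$; we must show that $Q>Q_0$.
To bound $Q_0$ we use
\begin{equation}
\label{E:target}
  \delta(n-1,m)\ge f(d',n-2-d'),\qquad\text{where } d':=\max(d,\lceil n/2\rceil).
\end{equation}
Note that $u-t=r-d$.

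\medskip
\emph{Case 1: $r\le d+4$ and $e=1$.}
We show that each $D_a$ is less than $\delta(n-1,m)$.
If $\binom a3\le(a-1)(C-h_2)$, then $D_a<f(d,h_2)\le\delta(n-1,m)$.
Otherwise
\[
  C-d-3\le C-h_2<\frac{a(a-2)}6\le\frac{d(d-2)}6,
\]
which forces $d\le5$.
If $C-h_2\le1$, then $D_a\le C+\binom d3-d^2-1<0$.
If $C-h_2\ge2$, then $a=d=5$ and $h_2=8$, so $D_a=-8$.

\medskip
\emph{Case 2: $r\le d+4$ and $e\ge2$.}
If $e\ge3$, then $\rho\ge3$.
Since $t\ge u-4$, Lemma~\ref{L:E}(b) gives $E\le(\rho-3)w$.
Also $w+\kappa\ge C-h_2+1$.
So \eqref{E:Q} gives
\begin{equation}
\label{E:Q3}
  Q\ge2C+r+w+\kappa\ge3C+e+1\ge3C+4\qquad\text{if $e\ge3$.}
\end{equation}
By this and \eqref{E:Q2}, $Q\ge2C+r$ for all $e \ge 2$.
If $d=3$, or if $d=4$ and $r\le5$, then $2C+r>rC-d^2\ge Q_0$, and we are done.
So assume that $d\ge5$, or that $d=4$ and $r\ge6$.
Substituting \eqref{E:target} in the definition of $Q_0$ gives the following table.
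\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c}
$r-d$ & $(d',\,n-2-d')$ & upper bound for $Q_0$\\ \hline
$\le-1$ & $(d,\,r-1)$ & $C+(r-1)^2$\\
$0$ & $(d+1,\,d-2)$ & $2C+5$\\
$1$ & $(d+1,\,d-1)$ & $2C+d+2$\\
$2$ & $(d+2,\,d-1)$ & $C+2d+6$\\
$3$ & $(d+2,\,d)$ & $C+2d+4$\\
$4$ & $(d+3,\,d)$ & $d+9$
\end{tabular}
\end{center}
For $d\ge4$, every entry of the last column is less than $3C+4$.
By \eqref{E:Q3}, this settles $e\ge3$.
For $e=2$, we use \eqref{E:Q2}.
\begin{itemize}
\item If $r<d$, then $C\ge\binom{r+1}2$, so
$Q-C\ge\binom{r+1}2+r+\binom{r-3}2=(r-1)^2+5$.
\item If $r=d$, then $r\ge5$, so $Q\ge2C+6$.
\item If $r=d+1$, then $r\ge6$, so $Q\ge2C+d+4$.
\item If $r\ge d+2$, then $r\ge6$, so $Q\ge2C+d+5>C+2d+6$.
\end{itemize}
In each instance $Q>Q_0$.

\medskip
\emph{Case 3: $r\ge d+5$.}
Write $r=d+5+z$, so that $n=2d+6+z\ge12$.
Let $p(y)=(y^3-7y^2+10y-8)/2$.
The right side of \eqref{E:target} equals $p(n/2)$ if $n$ is even.
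If $n=2y-1$, it exceeds $p(n/2)$ by $(4y^2-22y-25)/16$,
which is positive because $y\ge7$.
Therefore $Q_0\le rC-d^2-p(n/2)$.
On expanding, this becomes
\begin{equation}
\label{E:sigma}
  Q_0\le 2C+r-\sigma,\qquad\text{where }
  \sigma:=\frac{(z+4)(4d^2+6dz+z^2-4)}{16}-1 .
\end{equation}
Since $2C+r=d^2+z+5$ and $\sigma\ge d^2+z-2$, we get $Q_0\le7$.
If $E=0$ or $E\le(\rho-3)w$, then \eqref{E:Q} gives $Q\ge2C+r-w\ge r\ge8$,
and we are done.

Otherwise put $y=u-1$.
Lemma~\ref{L:E} gives $\rho\ge4$, $y\ge5$, $d\ge t+2$ and $0\le t<3y/4$.
We have $z+4=y-t$ and $2d+z\ge y+t$.
The function $(1-x)(1+x)^2$ is concave on $[0,3/4]$ and exceeds $3/4$ at both endpoints.
Hence
\[
  \sigma\ge\frac{(y-t)\bigl((y+t)^2-4\bigr)}{16}-1\ge\frac{3y^3}{64}-\frac y4-1 .
\]
On the other hand, $y^3-(y-3/2)^3\ge\frac92y(y-3/2)\ge15y$.
So Lemma~\ref{L:E}(c) gives
\[
  E\le\frac{y^3}{24}-\frac{5y}8<\sigma .
\]
By \eqref{E:Q} and \eqref{E:sigma}, $Q\ge2C+r-E>Q_0$.
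\end{proof}

\begin{remark}
Proposition~\ref{P:local} is sharp whenever $11\le n\le2m$.
Indeed, choose $d\le m$ and $h_2 = n-2-d \ge 1$ with $f(d,h_2)=\delta(n-1,m)$.
By Lemma~\ref{L:cubic}, the locus $L_{(1,d,h_2,1)}$ has excess at least $\delta(n-1,m)-1$.
\end{remark}

\section{The largest components}
\label{S:components}

\begin{theorem}
\label{T:generators}
Suppose that $1\le n\le2m$. Then $\ex\frakB_{n,k}^{(m)}=\delta(n,m)$.
If $n\ge2$, then the following also hold.
\begin{enumerate}
\item[(a)] The locus $Y \subseteq \frakB_{n,k}^{(m)}$ of algebras
that are not local with $\mm^3=0$ has excess exactly $\delta(n-1,m)$.
\item[(b)] The irreducible components of $\frakB_{n,k}^{(m)}$
of excess greater than $\delta(n-1,m)$ are the closures of the $Z_{d,r}$ with
\[
  1+d+r=n,\qquad d\le m,\qquad f(d,r)>\delta(n-1,m).
\]
These closures are distinct.
\end{enumerate}
\end{theorem}

\begin{proof}
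We fix $m$ and use induction on $n$.
For $n=1$, the variety $\frakB_{1,k}$ is a single orbit of dimension $1$.
Let $n\ge2$.
By Lemma~\ref{L:product} and the inductive hypothesis,
the nonlocal algebras in $\frakB_{n,k}^{(m)}$ form a locus of excess
\[
  \max_{n_1+n_2=n}\bigl(\delta(n_1,m)+\delta(n_2,m)\bigr),
\]
where $n_1,n_2 \ge 1$.
By Lemma~\ref{L:superadditive} this is $\delta(n-1,m)$, attained at $n_2=1$.
The rest of $Y$ is a finite union of loci $L_\hh$ with $h_3\ge1$ and $d\le m$,
and these have smaller excess by Proposition~\ref{P:local}.
This proves (a).

The complement of $Y$ is the union of the $Z_{d,r}$ with $d\le m$.
So Lemmas \ref{L:Z}, \ref{L:maximum} and~\ref{L:superadditive}
give $\ex\frakB_{n,k}^{(m)}=\delta(n,m)$.
It also follows that every component of excess greater than $\delta(n-1,m)$
is the closure of some $Z_{d,r}$.

Conversely, suppose that $d \le m$ and $f(d,r)>\delta(n-1,m)$.
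Then $d\ge1$ and $1 \le r<\binom d2$, so $Z_{d,r}$ is defined.
By what we have shown, it lies in a component that is the closure of some $Z_{d',r'}$.
To finish (b), it suffices to show that any such containment forces $(d',r')=(d,r)$.
The open set $\frakB_{n,k}^{(d)}$ contains $Z_{d,r}$, so it meets $Z_{d',r'}$.
Thus $d'\le d$.
Next, the algebras $A$ whose dual module $A^*$ can be generated by $r$ elements
form an open set.
For local $A$, this condition says that the socle has dimension at most $r$.
It is satisfied by some member of $Z_{d,r}$:
choose the multiplication $\Sym^2(\mm/\mm^2)\to\mm^2$
so that one of its coordinates is a nondegenerate bilinear form.
It is therefore satisfied by some member of $Z_{d',r'}$, and so $r'\le r$.
Since $d'+r'=d+r$, the two pairs are equal.
\end{proof}

\begin{theorem}
\label{T:main}
For every field $k$ and every $n\ge1$, we have $\dim\frakB_{n,k}=n^2+\delta(n)$.
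Explicitly, $\dim\frakB_{n,k}=n^2$ for $n\le10$, and for $n\ge11$,
\[
  \dim\frakB_{n,k}=\frac2{27}n^3+\frac19n^2+
  \begin{cases}
    \frac53n-1, & n\equiv0\pmod3,\\[2pt]
    \frac{14}9n-\frac{20}{27}, & n\equiv1\pmod3,\\[2pt]
    \frac53n-\frac{37}{27}, & n\equiv2\pmod3.
  \end{cases}
\]
Over an algebraic closure of $k$, the following hold.
\begin{enumerate}
\item[(a)] For $n\ge11$, the only component of this dimension
is the closure of $Z_{d_n,\,n-1-d_n}$.
\item[(b)] For $n\ge2$, the algebras that are not local with $\mm^3=0$
form a family of dimension $n^2+\delta(n-1)$.
The components of dimension larger than this are exactly
the closures of the $Z_{d,\,n-1-d}$ with $f(d,n-1-d)>\delta(n-1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $m=n$ in Theorem~\ref{T:generators},
and use Lemmas \ref{L:maximum} and~\ref{L:superadditive}.
The displayed expression is $n^2+f(d_n,n-1-d_n)$.
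\end{proof}

\begin{remark}
We have $\delta(n)-\delta(n-1)=\frac29n^2+O(n)$.
Replacing $d_n$ by $d_n+x$ lowers $f(d,n-1-d)$ by $\frac12nx^2+O(n|x|+|x|^3)$.
So Theorem~\ref{T:main}(b) lists $\frac43\sqrt n+O(1)$ components.
\end{remark}

\begin{corollary}
Fix $n\ge11$. As the prime power $q$ tends to infinity,
\[
  \sum_A\frac1{\#\Aut A}=q^{\delta(n)}\bigl(1+O_n(q^{-1/2})\bigr),
\]
where $A$ runs through the isomorphism classes of rank-$n$ $\F_q$-algebras.
\end{corollary}

\begin{proof}
The sum equals $\#\frakB_n(\F_q)/\#\GL_n(\F_q)$.
Apply the Lang--Weil estimate \cite{LW}, using Theorem~\ref{T:main}(a).
The implied constant is independent of the characteristic
because $\frakB_n$ is of finite type over $\Z$.
\end{proof}

\section{Hilbert schemes in the range $m\ge n/2$}
\label{S:Hilbert}

In this range, \cite[Theorem~12.2]{Poonen} gives $\dim\Hilb_n(\Aff^m)_k$
up to an error $O(n^{8/3})$.
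We can now remove the error term.

\begin{theorem}
\label{T:Hilbert}
Let $k$ be any field, and suppose that $1 \le n\le2m$. Then
\[
  \dim\Hilb_n(\Aff^m)_k=nm+\delta(n,m).
\]
For $n\le10$ this is $nm$.
For $n\ge11$ it is
\[
  nm+r\left(\binom d2-r\right)-d^2,\qquad\text{where }
  d=\min\left(m,\left\lfloor\frac{2n-2}3\right\rfloor\right)\text{ and } r=n-1-d .
\]
In the latter case, exactly one geometric component has this dimension.
Its general member is supported at one point and has Hilbert function $(1,d,r)$.
\end{theorem}

\begin{proof}
Combine Theorem~\ref{T:generators} with
Lemmas \ref{L:Hilbert}, \ref{L:maximum} and~\ref{L:superadditive}.
\end{proof}

\begin{remark}
Some lower bound on $m$ in terms of $n$ is necessary.
For fixed $m\ge3$ we have $\delta(n,m)=0$ for large $n$,
while $\dim\Hilb_n(\Aff^m)_k$ has order of magnitude $n^{2-2/m}$ \cite{BI}.
We do not claim that $n/2$ is the best such bound.
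\end{remark}

\end{document}
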